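\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathcal D}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The Parabolic Signorini Problem.\\ Differences of Solutions and Generic Regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In every dimension, and with no monotonicity in time, the free boundary of the parabolic Signorini problem with generic data is shown to be a regular hypersurface of space-time outside a discrete set of points. Away from these points the time derivative is continuous. The proof rests on a new monotonicity formula, which holds for the difference of any two solutions.
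\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

In the parabolic Signorini problem, also called the (nondynamic) thin obstacle problem, a caloric function is held above a given function on a flat part of the boundary, and heat is supplied there only where the two touch. Let $n\ge2$, let $\Omega\subset\R^n_+=\{x_n>0\}$ be a bounded Lipschitz domain, and let $\Gamma$ be a relatively open part of $\partial\Omega$ lying on $\{x_n=0\}$. One looks for $u$ such that
\begin{equation}\label{problem}
\begin{cases}
\partial_tu-\Delta u=0 &\text{in }\Omega\times(0,T),\\
u\ge\psi,\quad \partial_\nu u\ge0,\quad (u-\psi)\,\partial_\nu u=0 &\text{on }\Gamma_T:=\Gamma\times(0,T),\\
u=\phi &\text{on the rest of the parabolic boundary,}
\end{cases}
\end{equation}
where $\partial_\nu=-\partial_n$. We call the data \emph{admissible} if $\psi(x',t)$ and $\phi(x,t)$ are smooth up to the boundary, $\phi\ge\psi$ on $\Gamma\times\{0\}$, and $\phi>\psi$ on $\partial\Gamma\times[0,T]$. The free boundary is the boundary in $\Gamma_T$ of the coincidence set $\{u=\psi\}$. Two basic questions are whether $\partial_tu$ is continuous and whether the free boundary is regular in space and time.

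The space gradient of $u$ is H\"older continuous (\cite{A}, \cite{AU}), with optimal exponent $1/2$ (\cite{DGPT}, \cite{ACM}), and $\partial_tu$ is locally bounded (\cite{PZ}). Athanasopoulos, Caffarelli and Milakis \cite{ACM} deduced from quasi-convexity that the positive part of $\partial_t(u-\psi)$ is continuous. They also answered both questions near non-degenerate free boundary points, as did Petrosyan and Zeller \cite{PZ}, building on Danielli, Garofalo, Petrosyan and To \cite{DGPT}. Near a point where the solution leaves the obstacle with order $3/2$, $\partial_tu$ is continuous and the free boundary is $C^{1,\alpha}$ in space and time. It is $C^\infty$ there if $\psi\equiv0$ (\cite{BSZ}).

At all other free boundary points the order is at least $2$. We call such points \emph{degenerate}. They can make up the whole free boundary at all times, as for $u=\operatorname{Re}(x_1+ix_n)^{7/2}$, and so one asks, following Schaeffer \cite{Sch}, what happens generically. For stationary problems generic regularity has been obtained in low dimensions: see \cite{FRS1}, \cite{K} for the thick obstacle and \cite{FR}, \cite{FT} for the thin one. For evolution problems the results we know concern solutions that are monotone in time: see \cite{FRS2}, \cite{Co} for the Stefan problem. For increasing solutions of (\ref{problem}) with a time independent obstacle, Fern\'andez-Real and Ros-Oton \cite{FR} proved that almost every time is free of degenerate points when $n=2$. Very recently Carducci, Colombo and Torres-Latorre \cite{CCT} proved this for $n\le4$.

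The aim of this paper is to answer both questions for generic data, in all dimensions and without monotonicity in time. Our main result (Theorems \ref{main} and \ref{global}) is the following.
\begin{quote}
\emph{After almost every small perturbation, from an explicit family, of the obstacle alone or of the lateral data alone, each compact subset of $\Gamma_T$ contains only finitely many degenerate points. Away from them the free boundary is a $C^{1,\alpha}$ hypersurface of space-time, of class $C^\infty$ for the zero obstacle, and $\partial_tu$ is continuous.}
\end{quote}
We also show that the exceptional points have order $2$ or $3$, and that those of order $3$ are of Morse type. The word ``finitely many'' cannot be replaced by ``no'' (Remark \ref{sharp}). Our statement concerns all times for almost all data, while that of \cite{CCT} concerns almost all times for all increasing solutions, so neither contains the other.

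The tool is a monotonicity formula for the difference of two arbitrary solutions (\S\ref{formula}). The formulas of Almgren, Weiss and Monneau type (\cite{Po}, \cite{GP}, \cite{DGPT}) concern one solution, or its difference from a homogeneous one. We construct, for each integer $k\ge1$, an indefinite quadratic form $\Phi_k$ that is monotone along the $k$-homogeneous rescalings of any difference. In \S\ref{pairs} we deduce that if two solutions are both degenerate at the origin, then $\Phi_2$ of their difference is essentially nonpositive at every scale. On the other hand $\Phi_2$ is positive on affine functions of $x'$. It follows (\S\ref{generic}) that, when the obstacle is perturbed by an affine function, the $n$ coefficients of that function are a Lipschitz function of the position $(x',t)\in\R^n$ of a degenerate point. The area formula then counts these points. Finally, in \S\ref{arbitrary}, the forms $\Phi_k$ show that for arbitrary data all free boundary points of finite order lie on Lipschitz graphs whose dimension is dictated by the blow ups.

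The use of an indefinite form to control differences of solutions is borrowed from the cone conditions of the theory of inertial manifolds (see \cite{MS}) and from the theory of absolute stability in control. The material of \S\ref{order} is essentially known, and its sources are given there.

\section{A monotonicity formula for differences}\label{formula}

If $u$ and $\bar u$ satisfy the boundary condition in (\ref{problem}) with the same obstacle, then $d=u-\bar u$ satisfies
\begin{equation}\label{sign}
d\,\partial_nd=-(u-\psi)\,\partial_n\bar u-(\bar u-\psi)\,\partial_nu\ge0\qquad\text{on }\{x_n=0\}.
\end{equation}
Nothing else about the boundary condition is used in this section.

Put $H:=\partial_t-\Delta$. In self-similar variables, $w(y,\tau):=d(e^{-\tau}y,-\frac12e^{-2\tau})$ solves
\begin{equation}\label{selfsim}
w_\tau=Lw+g,\qquad L:=\Delta-y\cdot\nabla,\qquad g(y,\tau):=e^{-2\tau}(Hd)(e^{-\tau}y,-\tfrac12e^{-2\tau}).
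\end{equation}
If $p$ is caloric and parabolically homogeneous of degree $\lambda$ for $t<0$, its \emph{profile} $\hat p:=p(\cdot,-\frac12)$ satisfies $-L\hat p=\lambda\hat p$.

Let $d\gamma=e^{-|y|^2/2}dy$ on $\R^n_+$ and $d\gamma'=e^{-|y'|^2/2}dy'$ on $\{y_n=0\}$. We write $\ip{\cdot}{\cdot}$ and $\|\cdot\|$ for the product and the norm of $L^2=L^2(\gamma)$, and $W^m$ for the space of functions with $m$ derivatives in $L^2$. Smooth functions with bounded support are dense in $W^m$, the operator $L:W^2\to L^2$ is bounded, and
\begin{equation}\label{green}
\ip{Lw}{z}=-\ip{\nabla w}{\nabla z}-\int_{\{y_n=0\}}z\,\partial_nw\,d\gamma'.
\end{equation}
A quadratic form and its symmetric bilinear form are denoted by the same letter.

We begin on the half line $(0,\infty)$, with the same notation. Let $A:=y-\partial_y$, so that $h_i:=A^i1$ are the Hermite polynomials and $-Lh_i=ih_i$. The next lemma says that, for an integer $j$, the product $-w(0)w'(0)$ is a square up to a total derivative along the flow $w_\tau=(L+j)w$.

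\begin{lemma}\label{oned}
For every $j\in\mathbb Z$ there are a bounded quadratic form $q_j$ on $L^2$ and a lower semicontinuous $2$-homogeneous functional $D_j:L^2\to[0,\infty]$ such that:
\begin{enumerate}
\item[(i)] $q_j\big(w,(L+j)w\big)=w(0)w'(0)+D_j(w)$ for all $w\in W^2$;
\item[(ii)] if $j<0$, then $q_j(w)=-\|w\|^2$, and $D_j(w)=0$ only for $w=0$;
\item[(iii)] if $j\ge0$, then $(-1)^{j+1}q_j(h_j)>0$, and $D_j(w)=0$ only for $w$ in the span of $h_j,\dots,h_{2j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j<0$ take $D_j(w)=\|w'\|^2+|j|\,\|w\|^2$; then (i) is (\ref{green}). Let $j\ge0$.

\emph{Step I: $A$ is an isomorphism of $W^{m+1}$ onto $W^m$ for every $m\ge0$.}

If $z$ is smooth with bounded support, an integration by parts gives $\|Az\|^2=\|z\|^2+\|z'\|^2$; the boundary term $yz^2$ vanishes at $0$. If $w$ is smooth with bounded support, so is $z(y)=e^{y^2/2}\int_y^\infty w\,d\gamma$, and $Az=w$. This settles $m=0$. The general case follows by induction from $(Az)^{(m)}=Az^{(m)}+mz^{(m-1)}$. We also record the identities
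\begin{equation}\label{commute}
\partial_yA=1-L,\qquad (L+i)A^i=A^iL,\qquad \partial_y^iL=(L-i)\partial_y^i .
\end{equation}

\emph{Step II: the interior terms.}

Write $w=A^jz$ and $\beta_i=\beta_i(z):=z^{(i)}(0)$. Set
$$
q_j(w):=\sum_{i=0}^jc_i\|z^{(i)}\|^2+B(z),\qquad c_i:=(-1)^{j-i+1}\frac{j!}{i!},\qquad D_j(w):=\|z^{(j+1)}\|^2,
$$
where $B$ is a quadratic form in $\beta_0,\dots,\beta_{j-1}$ to be chosen. By Step I, $q_j$ is bounded and $D_j$ is lower semicontinuous on $L^2$. If $D_j(w)=0$, then $z$ is in the span of $h_0,\dots,h_j$, and so $w$ is in the span of $h_j,\dots,h_{2j}$.

Let $w\in W^2$. Then $z\in W^{j+2}$ and $(L+j)w=A^jLz$. By (\ref{green}) and (\ref{commute}),
$$
\ip{z^{(i)}}{(Lz)^{(i)}}=-\|z^{(i+1)}\|^2-i\|z^{(i)}\|^2-\beta_i\beta_{i+1}.
$$
Since $c_{i-1}=-ic_i$ and $c_j=-1$, the sum telescopes:
$$
q_j\big(w,(L+j)w\big)=D_j(w)-\sum_{i=0}^jc_i\beta_i\beta_{i+1}+B(z,Lz).
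$$
Thus (i) holds provided that
\begin{equation}\label{needB}
B(z,Lz)=R(z):=w(0)w'(0)+\sum_{i=0}^jc_i\beta_i\beta_{i+1}.
\end{equation}

\emph{Step III: the boundary terms.}

Call a linear combination of the functionals $\beta_i$ even (odd) if only even (odd) indices occur. By (\ref{commute}), $\beta_{i+2}(z)=\beta_i((L+i)z)$. Hence an even functional with top index $2a$ is $(P(L)z)(0)$ for a unique polynomial $P$ of degree $a$, and an odd one with top index $2a+1$ is $(\tilde P(L)z)'(0)$ for a unique $\tilde P$ of degree $a$. To their product we attach the symbol $P(s)\tilde P(\tilde s)$, and we extend this linearly to sums of such products. If $B$ is such a sum, with symbol $2S(s,\tilde s)$, then $B(z,Lz)$ has symbol $(s+\tilde s)S(s,\tilde s)$.

Put $\lambda_i(z):=(A^iz)(0)$ and $\mu_i(z):=(A^iz)'(0)$. By (\ref{commute}),
$$
\lambda_{i+1}=-\mu_i,\qquad \mu_{i+1}(z)=\lambda_i\big((i+1-L)z\big).
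$$
So $\lambda_i$ has the parity of $i$ and $\mu_i$ has the opposite parity. Therefore $R$ is a sum of products of an even and an odd functional, with indices at most $j+1$. It suffices to show that its symbol vanishes on $\tilde s=-s$. Indeed, division by $s+\tilde s$ lowers the degree in each variable by one, and so produces a solution $B$ of (\ref{needB}) with indices at most $j-1$.

Let $\pi_i(s)$ and $\varrho_i(s)$ be the symbols of $\beta_i\beta_{i+1}$ and $\lambda_i\mu_i$ on $\tilde s=-s$. On this line, composing a functional of the parity of $i$ with $L$ multiplies its symbol by $(-1)^is$. Hence $\pi_0=\varrho_0=1$ and
$$
\pi_{i+1}=\big(i+(-1)^is\big)\pi_i,\qquad \varrho_{i+1}=-\big(i+1+(-1)^{i+1}s\big)\varrho_i .
$$
By induction $\pi_{i+1}=(-1)^is\varrho_i$, and so $\varrho_{i+1}=-(i+1)\varrho_i+\pi_{i+1}$. Solving this recursion gives $\varrho_j=-\sum_{i=0}^jc_i\pi_i$, which is the required identity.

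Finally, odd functionals vanish at $z=1$. Thus $B(1)=0$ and $q_j(h_j)=c_0\|1\|^2$, which has the sign of $(-1)^{j+1}$.
\end{proof}

Our main theorem uses only $j\le2$, where the forms can be checked by hand: $q_0(w)=-\|w\|^2$,
$$
q_1(Az)=\|z\|^2-\|z'\|^2,\qquad q_2(A^2z)=-2\|z\|^2+2\|z'\|^2-\|z''\|^2-2z(0)z'(0).
$$

We return to $\R^n_+$. Let $\chi_\alpha(y')$ be the orthonormal basis of Hermite polynomials of $L^2(\gamma')$, and expand $w=\sum_\alpha w_\alpha(y_n)\chi_\alpha(y')$. For an integer $k\ge1$ set
$$
\Phi_k(w):=\sum_\alpha q_{k-|\alpha|}(w_\alpha),\qquad \DD_k(w):=\sum_\alpha D_{k-|\alpha|}(w_\alpha).
$$
By Lemma \ref{oned}, $\Phi_k$ is a bounded quadratic form on $L^2$, and $\DD_k\ge0$ is lower semicontinuous.

\begin{thm}\label{mono}
Let $I$ be an interval. Let $w\in L^2(I;W^2)$, with $w_\tau\in L^2(I;L^2)$, satisfy $w_\tau=Lw+g$, and suppose that $w\,\partial_nw\ge0$ on $\{y_n=0\}$. Then, with $C=C(n,k)$,
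\begin{equation}\label{monoineq}
\frac{d}{d\tau}\Big(e^{2k\tau}\Phi_k(w)\Big)\ge e^{2k\tau}\Big(2\DD_k(w)-C\|w\|\,\|g\|\Big).
\end{equation}
Moreover, for any nonzero $P\in L^2$:
\begin{enumerate}
\item[(a)] if $P$ is a polynomial and $-LP=kP$, then $\Phi_k(P)<0$ when $P$ is even in $y_n$, and $\Phi_k(P)>0$ when $P$ is odd in $y_n$;
\item[(b)] if $P$ is an affine function of $y'$, then $\Phi_2(P)>0$;
\item[(c)] if $-LP=\lambda P$ in $\R^n_+$ with $\lambda<k$, then $\DD_k(P)>0$.
\end{enumerate}
\end{thm}

\begin{proof}
The $\alpha$-component of $(L+k)w$ is $(L+k-|\alpha|)w_\alpha$. By Lemma \ref{oned}(i) and Parseval's identity for the traces,
$$
\Phi_k\big(w,(L+k)w\big)=\int_{\{y_n=0\}}w\,\partial_nw\,d\gamma'+\DD_k(w)\ge\DD_k(w).
$$
The left side of (\ref{monoineq}) equals $2e^{2k\tau}\Phi_k(w,(L+k)w+g)$, so (\ref{monoineq}) follows.

In (a), $P_\alpha$ is a multiple of $h_{k-|\alpha|}$, and only even (respectively odd) values of $k-|\alpha|$ occur. The signs are then given by Lemma \ref{oned}(iii). In (b), $\Phi_2(P)$ is a nontrivial combination of $q_2(1)$ and $q_1(1)$ with nonnegative coefficients, and $jq_j(1)=D_j(1)>0$ for $j\ge1$ by (i) and (iii). In (c), if $\DD_k(P)=0$, then $P$ is a finite combination of the polynomials $\chi_\alpha h_i$ with $|\alpha|+i\ge k$. These are linearly independent eigenfunctions of $-L$ with eigenvalues at least $k$, so $P=0$.
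\end{proof}

\section{A general implication on pairs of contact points}\label{pairs}

In this section we localize the formula and apply it to two solutions that touch the obstacle to high order. We regard $\Gamma_T$ as an open subset of $\R^{n-1}\times\R=\R^n$ with the \emph{Euclidean} distance. For $X=(x_0,t_0)\in\Gamma_T$ we write $v^X(x,t):=v(x_0+x,t_0+t)$, and we set $Q_r^+:=B_r^+\times(-r^2,r^2)$.

\subsection{The order of contact}\label{order}

For admissible data, (\ref{problem}) has a unique variational solution, and the comparison principle holds (see \cite{DL} and \cite[\S\S1, 3]{DGPT}). In particular the solution is bounded, and two solutions with the same $\phi$ and with obstacles $\psi,\bar\psi$ satisfy
\begin{equation}\label{comparison}
|u-\bar u|\le\sup_{\Gamma\times(0,t)}|\psi-\bar\psi|\qquad\text{in }\Omega\times(0,t).
\end{equation}

By Borel's lemma there is a smooth function $\Psi(x,t)$ whose Taylor series in $x_n$ at $x_n=0$ is $\sum_j\frac{x_n^{2j}}{(2j)!}(\partial_t-\Delta_{x'})^j\psi$. Then $v:=u-\Psi$ solves
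\begin{equation}\label{zero}
Hv=f\ \text{ for }x_n>0,\qquad v\ge0,\quad\partial_nv\le0,\quad v\,\partial_nv=0\ \text{ on }x_n=0,
\end{equation}
where $f=-H\Psi$ is \emph{flat}: it is smooth and vanishes to infinite order on $\{x_n=0\}$. Solutions of (\ref{zero}) in $Q_1^+$ satisfy, for some $\alpha>0$ (see \cite{AU}, \cite{DGPT}, \cite[\S2]{PZ}),
\begin{equation}\label{known}
\|\nabla v\|_{C^{\alpha}(Q^+_{1/2})}+\|\partial_tv\|_{L^\infty(Q^+_{1/2})}+\|D^2v\|_{L^2(Q^+_{1/2})}\le C\big(\|v\|_{L^\infty(Q_1^+)}+\|f\|_{C^1(Q_1^+)}\big).
\end{equation}

\begin{defn}\label{deforder}
The order of $X\in\Gamma_T$ is
$$
\kappa(X):=\liminf_{r\to0}\frac{\log\sup_{Q_r^+}|v^X|}{\log r}\in[0,\infty].
$$
We put $S_k:=\{\kappa\ge k\}$ for $k$ even and $S_k:=\{\kappa>k\}$ for $k$ odd. The points of $\Sigma(u):=S_2$ are called degenerate.
\end{defn}

The order does not depend on the choice of $\Psi$. Note that $\Sigma(u)$ may also contain interior points of the coincidence set.

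Fix $\rho\in(0,1)$ such that the closure of $X+Q_{3\rho}^+$ lies in $(\Omega\cup\Gamma)\times(0,T)$. Fix a radial cutoff $\eta\in C_c^\infty(B_\rho)$ with $0\le\eta\le1$ and $\eta=1$ on $B_{\rho/2}$. For a function $z$ on $Q^+_{2\rho}$ and $0<r\le\rho$ put
$$
[z]_r(y):=(\eta z)(ry,-r^2/2).
$$
The first lemma is Poon's frequency argument \cite{Po}, carried over to this problem in \cite[\S\S6--7]{DGPT}. We include the proof, which is short when $f$ is flat.

\begin{lemma}\label{blowup}
Let $\kappa=\kappa(X)<\infty$ and $M(r):=\|[v^X]_r\|$. Then $M(r)=r^{\kappa+o(1)}$ and $M(r)\le Cr^\kappa$ as $r\to0$. Every sequence $r\to0$ has a subsequence along which $v^X(rx,r^2t)/M(r)$ converges locally uniformly to a solution $p$ of (\ref{zero}) with $f=0$. This blow up $p$ has polynomial growth and, for $t\le0$, is nonzero and parabolically homogeneous of degree $\kappa$. Along the subsequence, in $L^2(\gamma)$,
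\begin{equation}\label{strong}
\frac{[v^X]_r}{M(r)}\to\hat p,\qquad\frac{r\,[\partial_iv^X]_r}{M(r)}\to\widehat{\partial_ip},\qquad\frac{r^2[\partial_tv^X]_r}{M(r)}\to\widehat{\partial_tp}.
\end{equation}
\end{lemma}

\begin{proof}
Take $X=0$. For every $l$ we have $|H(\eta v)|\le C_l|x|^l$, and the even reflection of $|\eta v|$ satisfies $H|\eta v|\le|H(\eta v)|$. Compare it with the solution of the Cauchy problem that starts at time $-2r^2$. For $(x,t)\in Q_r^+$ and $r\le\rho/2$ this gives
\begin{equation}\label{submean}
|v(x,t)|\le C\int_{\R^n_+}e^{-\frac13|y-\frac{x}{2r}|^2}\,|[v]_{2r}(y)|\,dy+C_lr^l\le CM(2r)+C_lr^l .
\end{equation}
Conversely, a bound $|v|\le C(|x|^2+|t|)^{\lambda/2}$ for $t\le0$ gives $M(r)\le Cr^\lambda$. Hence $\kappa=\liminf_{r\to0}\log M(r)/\log r$.

The function $w(\tau):=[v]_{e^{-\tau}}$ solves (\ref{selfsim}) with $\|g\|=O(e^{-l\tau})$ for all $l$. By (\ref{green}), $\ip{Lw}{w}=-\|\nabla w\|^2$. Also by (\ref{green}), $-Lw$ is a subgradient at $w$ of $\frac12\|\nabla\cdot\|^2$ restricted to functions with nonnegative trace. The chain rule \cite[Lemma 3.3]{Br} therefore gives $\frac{d}{d\tau}\|\nabla w\|^2=-2\ip{Lw}{w_\tau}$. With $N:=\|\nabla w\|^2/\|w\|^2$ we obtain, where $w\ne0$,
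\begin{equation}\label{poon}
\big|(\log\|w\|)'+N\big|\le\frac{\|g\|}{\|w\|},\qquad
N'=-\frac{2\ip{Lw+Nw}{Lw+Nw+g}}{\|w\|^2}\le\frac{\|g\|^2-\|Lw+Nw\|^2}{\|w\|^2}.
\end{equation}

Fix $\lambda>\kappa$. The function $e^{\lambda\tau}\|w\|$ is unbounded, so there are arbitrarily large $\tau_0$ at which it is at least $1$ and has nonnegative derivative. There $N\le\lambda+1$. For $\tau\ge\tau_0$, as long as $\|w\|\ge e^{-(\lambda+4)\tau}$, we have $\|g\|\le e^{-\tau}\|w\|$. Then (\ref{poon}) gives $N\le\lambda+2$, and in turn $\|w\|\ge e^{-(\lambda+3)\tau}$. By continuity these bounds hold for all $\tau\ge\tau_0$. Thus $N+e^{-2\tau}$ decreases to a limit, which by (\ref{poon}) is $\kappa$. Integrating the first relation in (\ref{poon}) gives the claims on $M$, and also $M(Rr)\le CR^{\kappa+1}M(r)$ for $1\le R\le\rho/r$ and $r$ small.

By (\ref{submean}) and (\ref{known}), the rescalings and their first derivatives are bounded by $CR^{\kappa+1}$ on $Q_R^+$ for $1\le R\le\rho/r$. A subsequence converges locally uniformly, with its space gradient, up to $x_n=0$, and smoothly in $x_n>0$. Dominated convergence gives (\ref{strong}), and so $\|\hat p\|=1$. By (\ref{poon}), the $\tau$-derivative of $w/\|w\|$ is square integrable at infinity, and $\|w(\tau+s)\|/\|w(\tau)\|\to e^{-\kappa s}$ for every $s$. Hence $p(e^{-s}y,-\frac12e^{-2s})=e^{-\kappa s}\hat p(y)$.
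\end{proof}

From now on blow ups are considered only for $t\le0$. In the next lemma, the gaps in (ii) are due to Franceschini and Savin \cite{FrS} in the elliptic case; for the parabolic gap $(2,3)$ see \cite{Co}.

\begin{lemma}\label{class}
Let $p$ be a blow up at a point of finite order $\kappa$.
\begin{enumerate}
\item[(i)] If $\kappa$ is an even (odd) integer, then $p$ is a caloric polynomial, even (odd) in $x_n$.
\item[(ii)] $\kappa\notin(2j,2j+1)$ for every integer $j\ge0$.
\item[(iii)] If $1<\kappa<2$, then $\kappa=3/2$ and $p=c\operatorname{Re}(x'\cdot e+ix_n)^{3/2}$ with $c>0$, $|e|=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (iii) is the classification in \cite[\S8]{DGPT}. Let $z(y_n):=\int\hat p\,d\gamma'$. Then $-Lz=\kappa z$, all derivatives of $z$ have polynomial growth, and $z(0)\ge0\ge z'(0)$. If $z'(0)=0$, then $\partial_np=0$ on the hyperplane, and the even reflection of $p$ is a polynomial by Liouville's theorem. If $z(0)=0$, the same holds for the odd reflection.

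If $\kappa$ is an integer, the Wronskian of $z$ and $h_\kappa$ is a multiple of $e^{y^2/2}$ with polynomial growth, so it vanishes. Thus $z$ is a multiple of $h_\kappa$, and (i) follows.

Let $\kappa\in(2j,2j+1)$. Then $p$ is not a polynomial, so $z(0)z'(0)<0$. Since $-Lz^{(i)}=(\kappa-i)z^{(i)}$, the numbers $m_i:=z^{(i)}(0)z^{(i+1)}(0)$ satisfy $m_{i+1}=-(\kappa-i)m_i$. Hence $m_{2j+1}>0$. But (\ref{green}) gives $m_{2j+1}=(\kappa-2j-1)\|z^{(2j+1)}\|^2-\|z^{(2j+2)}\|^2\le0$.
\end{proof}

At a free boundary point $v$ and $\nabla v$ vanish, so $\kappa>1$ by (\ref{known}). By (iii), a free boundary point outside $\Sigma(u)$ is a regular point in the sense of \cite{DGPT}, \cite{PZ}; the difference $\Psi-\psi=O(x_n^2)$ is invisible at order $3/2$. Off the free boundary, $u$ is smooth up to $\Gamma$. We may therefore quote \cite[Theorem 1.2, Proposition 3.1 and the corollary in \S3]{PZ} and \cite{BSZ} as follows.

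\begin{thm}\label{regular}
Near each free boundary point outside $\Sigma(u)$, the free boundary is, after a rotation of $\R^{n-1}$, a graph $x_{n-1}=G(x_1,\dots,x_{n-2},t)$ with $G\in C^{1,\alpha}$ in all variables. If $\psi\equiv0$, then $G\in C^\infty$. The derivative $\partial_tu$ extends continuously to every point of $\Gamma_T\setminus\Sigma(u)$.
\end{thm}

We shall also need the expansion at cubic points. The argument goes back to \cite{FRS1}; an expansion with a rate is proved in \cite{CCT}.

\begin{lemma}\label{cubic}
If $\kappa(X)\ge3$, then $v^X=p_X+o\big((|x|^2+|t|)^{3/2}\big)$ for $t\le0$, where
\begin{equation}\label{cubicform}
p_X(x,t)=x_n\big(\mu t-Ex'\cdot x'\big)+\tfrac16(\mu+2\operatorname{tr}E)\,x_n^3
\end{equation}
with a number $\mu\ge0$ and a symmetric matrix $E\ge0$.
\end{lemma}

\begin{proof}
If $\kappa>3$ take $p_X=0$. Let $\kappa=3$. By Lemmas \ref{blowup} and \ref{class}, the functions $r^{-3}v^X(rx,r^2t)$ are precompact, and their limits are odd cubic caloric polynomials for $t\le0$. These have the form (\ref{cubicform}), with the signs imposed by $\partial_np\le0$. For any $P$ of this form with $\mu\ge0$, $E\ge0$, (\ref{green}) gives
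$$
\frac{d}{d\tau}\ip{e^{3\tau}w}{\hat P}=e^{3\tau}\int_{\{y_n=0\}}w\,\partial_n\hat P\,d\gamma'+e^{3\tau}\ip{g}{\hat P}\le Ce^{-\tau}.
$$
So the bounded function $\ip{e^{3\tau}w}{\hat P}$ converges. These $P$ span all odd cubic caloric polynomials, and so the limit is unique.
\end{proof}

We say that $X$ is a \emph{cubic point of Morse type} if $\kappa(X)=3$, $\mu>0$ and $E$ is positive definite.

\subsection{Comparison of two contact points}

We can now state the form in which the monotonicity formula is used. It matters that the constant does not depend on the solutions, and that the bounds are required only after time $-r^2/2$.

\begin{prop}\label{key}
Let $k\ge1$ and $0<r\le\rho$. Let $v,\bar v$ solve (\ref{zero}) in $Q_{3\rho}^+$, each with its own flat right hand side. Suppose that $d=v-\bar v$ satisfies
$$
|d|\le\delta,\qquad|Hd|\le\delta x_n^{2k+2}\qquad\text{in }B_{2\rho}^+\times[-r^2/2,0].
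$$
Then, with $C=C(n,k,\rho)$,
\begin{equation}\label{almost}
s^{-2k}\Phi_k([d]_s)\ge r^{-2k}\Phi_k([d]_r)-C\delta^2r^4\qquad\text{for }0<s\le r.
\end{equation}
If the origin belongs to $S_k$ for both $v$ and $\bar v$, then
\begin{equation}\label{negative}
\liminf_{s\to0}s^{-2k}\Phi_k([d]_s)\le0,\qquad\text{and hence}\qquad\Phi_k([d]_r)\le C\delta^2r^{2k+4}.
\end{equation}
\end{prop}

\begin{proof}
Let $w(\tau)=[d]_s$ with $s=e^{-\tau}\le r$. By (\ref{known}), $w$ has the regularity required in Theorem \ref{mono}. By (\ref{sign}), and since $\eta$ is radial, $w\,\partial_nw\ge0$ on the hyperplane. Clearly $\|w\|\le C\delta$.

We have $H(\eta d)=\eta Hd-2\nabla\eta\cdot\nabla d-d\,\Delta\eta$, and the last two terms vanish in $B_{\rho/2}$. Therefore
$$
\|g(\tau)\|\le C\delta s^{2k+4}+Cs^{2-n/2}e^{-\rho^2/(16s^2)}\Big(\delta+\|\nabla d(\cdot,-s^2/2)\|_{L^2(B_\rho^+)}\Big).
$$
Multiply the equation for $d$ by $d$ times the square of a spatial cutoff. The boundary term has the favorable sign by (\ref{sign}), and we get $\int_{-r^2/2}^0\int_{B_\rho^+}|\nabla d|^2\le C\delta^2$. Since $d\tau=s^{-2}dt$, the Cauchy--Schwarz inequality yields
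$$
\int_{-\log r}^\infty e^{2k\tau}\|w\|\,\|g\|\,d\tau\le C\delta^2r^4 .
$$
Now (\ref{almost}) follows from (\ref{monoineq}).

If $v$ has order greater than $k$ at the origin, then $s^{-k}[v]_s\to0$. If the order is $k$ and $k$ is even, then by Lemmas \ref{blowup} and \ref{class}(i) the family $s^{-k}[v]_s$ is precompact in $L^2$ as $s\to0$. Its limits are polynomials $P$, even in $y_n$, with $-LP=kP$. The same applies to $\bar v$. So along a sequence $s^{-k}[d]_s$ converges to such a polynomial, possibly zero, and Theorem \ref{mono}(a) gives (\ref{negative}).
\end{proof}

\section{Further implications on the free boundary}\label{further}

\subsection{Generic regularity}\label{generic}

For $b=(b_0,b')\in\R\times\R^{n-1}$ let $\ell_b(x'):=b_0+b'\cdot x'$, and let $e_0:=(1,0)$. The main result of the paper is the following.

\begin{thm}\label{main}
Let $n\ge2$ and let $K\subset\Gamma_T$ be compact. There are smooth functions $\theta_1(t),\dots,\theta_m(t)$, vanishing near $t=0$ and independent of the data, with the following property. Let $(\psi,\phi)$ be admissible. Let $\BB\subset\R^n$ be a closed ball about the origin, so small that the obstacles
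$$
\psi_a(x',t):=\psi(x',t)-\sum_{i=1}^m\theta_i(t)\,\ell_{a_i}(x'),\qquad a=(a_1,\dots,a_m)\in\BB^m,
$$
are admissible together with $\phi$, and let $u_a$ be the corresponding solutions of (\ref{problem}). Then
\begin{equation}\label{count}
\int_{\BB^m}\#\big(\Sigma(u_a)\cap K\big)\,da<\infty .
\end{equation}
For almost every $a$, the set $\Sigma(u_a)\cap K$ is finite, and each of its points either has order $2$ or is a cubic point of Morse type.
\end{thm}

We first construct the perturbations. Fix $\rho$ as in \S\ref{order}, valid for all $X\in K$. The numbers $r_0\le\rho/2$ and $\sigma\le\rho^2/(16n)$ will be chosen in Lemma \ref{transversal}. Take times $t_1,\dots,t_m$ such that the sets
$$
K_i:=\{(x,t)\in K:\ r_0^2/2\le t-t_i\le2r_0^2\}
$$
are nonempty and cover $K$; then $t_i>8\rho^2$. Fix a smooth $\theta:\R\to[0,1]$ with $\theta=0$ on $(-\infty,-1]$, $\theta=1$ on $[0,\infty)$ and $|\theta^{(j)}|\le C^{j+1}(j!)^{3/2}$. Put
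$$
\theta_i(t):=\theta\Big(\frac{t-t_i}{\sigma}\Big),\qquad\Theta_i(x_n,t):=\sum_{j\ge0}\theta_i^{(j)}(t)\frac{x_n^{2j}}{(2j)!}.
$$
This is Tychonoff's series \cite{Ty}. It converges with all its derivatives to a caloric function that is even in $x_n$, equals $\theta_i$ on $x_n=0$, vanishes for $t\le t_i-\sigma$ and equals $1$ for $t\ge t_i$. Since $\Theta_i\ell_b$ is caloric, the functions
$$
v_a:=u_a-\Psi+\sum_i\Theta_i\,\ell_{a_i}
$$
solve (\ref{zero}) with one and the same $f$, and they can be used in Definition \ref{deforder} for $u_a$. By (\ref{comparison}), (\ref{known}) and the flatness of $f$, there is $\Lambda$, independent of $a$, such that
\begin{equation}\label{lip}
|v_a^X-v_a^{\bar X}|\le\Lambda|X-\bar X|,\qquad|f^X-f^{\bar X}|\le\Lambda|X-\bar X|\,x_n^6\qquad\text{in }Q_{2\rho}^+
\end{equation}
for all $X,\bar X\in K$. The constant $\Lambda$ depends on the data and on $r_0,\sigma$.

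Until the proof of the theorem we fix $i$ and all $a_l$ with $l\ne i$. We write $b=a_i$ and index the solutions by $b$. For $b,\bar b\in\BB$ let $z:=u_b-u_{\bar b}$ and $\ell:=\ell_{b-\bar b}$, and write $\|\ell\|_\infty:=\sup_\Omega|\ell|$. By (\ref{comparison}),
\begin{equation}\label{split}
v_b-v_{\bar b}=\ell+z\ \text{ for }t\ge t_i,\qquad|z|\le\|\ell\|_\infty,\qquad z=0\ \text{ for }t\le t_i-\sigma .
\end{equation}
Let $(x_0,t_0)\in K$ and $x\in B_\rho^+(x_0)$. In $B_{x_n}(x)\times(t_i-\sigma,t_i]$ compare $\pm z$ with the caloric function $\|\ell\|_\infty x_n^{-2}\big(|\cdot-\,x|^2+2n(t-t_i+\sigma)\big)$. We obtain
\begin{equation}\label{layer}
|z(x,t_i)|\le\|\ell\|_\infty\min\{1,\,2n\sigma/x_n^2\}.
\end{equation}
So at time $t_i$ the difference $v_b-v_{\bar b}$ is close to an affine function outside a thin layer, whatever the coincidence sets are. The next lemma carries this information to all smaller scales.

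\begin{lemma}\label{transversal}
The numbers $r_0$ and $\sigma$ can be chosen, depending only on $n$, $\Omega$ and $\rho$, so that the following holds with some $c=c(n,\Omega,\rho,\Lambda)>0$. If $b,\bar b\in\BB$ and $X,\bar X\in K_i$ satisfy $|X-\bar X|\le c|b-\bar b|$, then $d:=v_b^X-v_{\bar b}^{\bar X}$ satisfies
$$
\Phi_2([d]_s)\ge c\,|b-\bar b|^2s^4\qquad\text{for }0<s\le r_0 .
$$
\end{lemma}

\begin{proof}
Let $\beta:=|b-\bar b|>0$ and $\varepsilon:=\Lambda|X-\bar X|/\beta$. We take $c\le1/\Lambda$, so that $\varepsilon\le1$. The constants $C$ and $c_1$ below depend only on $n$, $\Omega$ and $\rho$.

Let $X=(x_0,t_0)$, and define $r\in[r_0,2r_0]$ by $t_0-r^2/2=t_i$. In $B_{2\rho}^+\times[-r^2/2,0]$,
$$
d=\ell^X+z^X+\big(v_{\bar b}^X-v_{\bar b}^{\bar X}\big),\qquad Hd=f^X-f^{\bar X}.
$$
By (\ref{lip}) and (\ref{split}), Proposition \ref{key} applies with $k=2$ and $\delta=C\beta$.

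Put $P(y):=\ell(x_0'+ry')$. Its coefficient vector has length between $r\beta/C$ and $C\beta$. So $\Phi_2(P)\ge c_1r^2\beta^2$ by Theorem \ref{mono}(b). By the Gaussian decay outside $B_{\rho/(2r)}$, by (\ref{layer}) and by (\ref{lip}),
$$
\|[d]_r-P\|\le C\beta\,(r^8+\omega+\varepsilon),\qquad\omega:=\big\|\min\{1,\,2n\sigma/(r_0y_n)^2\}\big\|.
$$
The form $\Phi_2$ is bounded, and $\|P\|+\|[d]_r\|\le C\beta$. Hence (\ref{almost}) gives, for $s\le r$,
$$
s^{-4}\Phi_2([d]_s)\ge r^{-4}\beta^2\big(c_1r^2-Cr^8-C\omega-C\varepsilon\big).
$$
First choose $r_0$ so that $C(2r_0)^6\le c_1/4$. By dominated convergence $\omega\to0$ as $\sigma\to0$, so we can then choose $\sigma$ with $C\omega\le c_1r_0^2/4$. This fixes the perturbations, and with them $\Lambda$. Finally, choose $c\le c_1/4$ so small that $C\varepsilon\le C\Lambda c\le c_1r_0^2/4$. The right side is then at least $c_1\beta^2/4$.
\end{proof}

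As a consequence, the position of a degenerate point determines the parameter.

\begin{prop}\label{lipschitz}
There is a Lipschitz map $F:\R^n\to\BB$, with constant at most $1/c$, such that
$$
X\in\Sigma(u_b)\cap K_i\quad\Longrightarrow\quad b=F(X).
$$
\end{prop}

\begin{proof}
Let $X\in\Sigma(u_b)\cap K_i$ and $\bar X\in\Sigma(u_{\bar b})\cap K_i$, with $b\ne\bar b$. If $|X-\bar X|\le c|b-\bar b|$, then Lemma \ref{transversal} contradicts the first inequality in (\ref{negative}) with $k=2$. Hence $|b-\bar b|\le|X-\bar X|/c$ for all such pairs. So $X\mapsto b$ is a well defined Lipschitz map on a subset of $K_i$. Extend it by Kirszbraun's theorem and project onto $\BB$.
\end{proof}

It remains to discard the points of order at least $3$ that are not of Morse type. We need two lower bounds. For $X\in K_i$ and $0<s\le r_0$, with a smaller $c>0$,
\begin{align}
\big\|[(v_b-v_{\bar b})^X]_s\big\|&\ge c\,|b-\bar b|\,s^2&&\text{for all }b,\bar b\in\BB,\label{lowone}\\
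\big|(v_b-v_{\bar b})^X(se_n,0)\big|&\ge c\,|b-\bar b|\,s&&\text{if }b-\bar b\text{ is parallel to }e_0.\label{lowtwo}
\end{align}
The first is Lemma \ref{transversal} with $\bar X=X$. For the second, let $b-\bar b=\lambda e_0$ with $\lambda>0$. By (\ref{split}), $v_b-v_{\bar b}$ is caloric and nonnegative for $t\ge t_i$. By (\ref{layer}), at time $t_i$ it is at least $\lambda/2$ on $B_\rho^+(x_0)\cap\{x_n>\rho/2\}$. So it lies above the caloric function in $B_\rho^+(x_0)$ that has zero lateral data and starts from $\lambda/2$ times the indicator of this set. Hopf's lemma for the latter gives (\ref{lowtwo}).

\begin{prop}\label{morse}
For almost every $b\in\BB$, every point of $K_i$ that has order at least $3$ for $u_b$ is a cubic point of Morse type.
\end{prop}

\begin{proof}
Let $D$ be the set of $X\in K_i$ that have order at least $3$ for $u_{F(X)}$ and for which $\mu\det E=0$ in (\ref{cubicform}). We must show that $|F(D)|=0$. The set $D$ is Borel, since $\kappa$ and $p_X$ are obtained from continuous functions of $X$ by limits along $r=2^{-j}$. The map $F$ sends null sets to null sets. By the theorems of Egorov and Lusin we may thus replace $D$ by a compact subset on which $X\mapsto p_X$ is continuous and
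$$
|v_{F(X)}^X-p_X|\le\vartheta(r)\,r^3\qquad\text{in }Q_r^+\cap\{t\le0\},\quad r\le2\rho,
$$
with a single bounded nondecreasing $\vartheta$ such that $\vartheta(0+)=0$. The constants below may depend on this subset, but not on $\varepsilon$ or $s$.

Fix $\varepsilon\in(0,1)$. Take a grid of small cubes in $\R^n$ such that, in each cube meeting $D$, the coefficients of all $p_X$ are within $\varepsilon$ of those of one of them, $p$. Either $p$ is independent of $t$, or it is invariant in a direction $\xi'\in\R^{n-1}$. For small $s$, cover the cube by closed boxes of total volume at most twice its own, of the following shape:
\begin{itemize}
\item in the first case, side $s^2$ in time and $\varepsilon s$ in each space direction;
\item in the second case, side $s$ along $\xi'$, $\varepsilon s$ in the other space directions, and $\varepsilon s^2$ in time.
\end{itemize}
Each box has volume $\varepsilon^{n-1}s^{n+1}$.

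Let $X,\bar X\in D$ lie in the same cube and the same box, with $X$ not later than $\bar X$. Put $b=F(X)$, $\bar b=F(\bar X)$ and $Z=X-\bar X$. Then $(v_b-v_{\bar b})^X=v_b^X-v_{\bar b}^{\bar X}(\cdot+Z)$. By the shape of the box, $|p(\cdot+Z)-p|\le C\varepsilon R^2s^3$ in $Q_{Rs}^+$ for $R\ge1$. Therefore
$$
|(v_b-v_{\bar b})^X|\le C\big(\varepsilon+\vartheta(CRs)\big)R^3s^3\qquad\text{in }Q_{Rs}^+\cap\{t\le0\},\quad1\le R\le\rho/s .
$$
For $s$ small, the left sides of (\ref{lowone}) and (\ref{lowtwo}) are then at most $C\varepsilon s^3$.

So the image under $F$ of this part of $D$ has diameter at most $C\varepsilon s$, and meets each line parallel to $e_0$ in a set of diameter at most $C\varepsilon s^2$. By Fubini's theorem its measure is at most $C\varepsilon^ns^{n+1}$, which is $C\varepsilon$ times the volume of the box. Summing over boxes and cubes gives $|F(D)|\le C\varepsilon$. Since $\varepsilon$ is arbitrary, $|F(D)|=0$.
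\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (\ref{comparison}), $v_a$ depends continuously on $a$. So $\kappa$ and $p_X$ are Borel functions of $(a,X)$. The set of $a$ with at least $l$ degenerate points in $K_i$ is the projection of a Borel set, and hence is measurable. So is the set of $a$ for which the conclusion of Proposition \ref{morse} fails.

Fix $i$ and the $a_l$ with $l\neq i$. By Proposition \ref{lipschitz} and the area formula,
$$
\int_\BB\#\big(\Sigma(u_b)\cap K_i\big)\,db\le\int_{\R^n}\#\big(F^{-1}(b)\cap K_i\big)\,db=\int_{K_i}|\det DF|\,dX\le c^{-n}|K_i|.
$$
The bound does not depend on the $a_l$. Integrating in them and summing over $i$ gives (\ref{count}). The last assertion follows from Proposition \ref{morse}, Fubini's theorem and the absence of orders in $(2,3)$.
\end{proof}

To treat all of $\Gamma_T$ at once, apply the construction to a sequence of compact sets exhausting $\Gamma_T$. This produces countably many triples $(K_i,\theta_i,\Theta_i)$, independent of the data, such that every compact subset of $\Gamma_T$ is covered by finitely many $K_i$.

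\begin{thm}\label{global}
Let $(\psi,\phi)$ be admissible. Let the $a_i$ be independent and uniformly distributed in the balls $\{|b|\le\varepsilon_i\}$, where the $\varepsilon_i>0$ are small and decrease sufficiently fast. Let $u$ solve (\ref{problem}) with either of the data
$$
\Big(\psi-\sum_i\theta_i\ell_{a_i},\ \phi\Big)\qquad\text{or}\qquad\Big(\psi,\ \phi+\sum_i\Theta_i\ell_{a_i}\Big).
$$
Then, with probability one:
\begin{enumerate}
\item[(i)] $\Sigma(u)$ has no accumulation point in $\Gamma_T$, and it consists of points of order $2$ and cubic points of Morse type;
\item[(ii)] outside $\Sigma(u)$ the free boundary is locally a $C^{1,\alpha}$ hypersurface of space-time, and is $C^\infty$ if the obstacle is zero;
\item[(iii)] $\partial_tu$ is continuous up to $\Gamma_T\setminus\Sigma(u)$.
\end{enumerate}
In particular, (i)--(iii) hold for a $C^\infty$-dense set of admissible obstacles when $\phi$ is fixed, and for a $C^\infty$-dense set of admissible lateral data when the obstacle and the initial data are fixed.
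\end{thm}

\begin{proof}
Choose the $\varepsilon_i$ so that both series converge in $C^\infty$, uniformly in $(a_i)$, stay in a prescribed neighborhood of zero, and keep the data admissible. Both series vanish at $t=0$.

Consider the first choice of data. The functions $\theta_i$ do not depend on the data, so Propositions \ref{lipschitz} and \ref{morse} apply to the variable $a_i$ for any fixed values of the others. The events involved are projections of Borel sets in a compact metrizable space, and hence are measurable. By Fubini's theorem, almost surely each $K_i$ contains finitely many degenerate points, all of the stated types. This is (i).

If $u$ is the solution for the first choice, then $u+\sum_i\Theta_i\ell_{a_i}$ is the solution for the second, with the same function $v_a$. So (i) holds for it too. Parts (ii) and (iii) follow from Theorem \ref{regular}.
\end{proof}

\begin{remark}\label{sharp}
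Degenerate points cannot be removed altogether. Take $\Omega=B_1^+$ with $\Gamma$ its flat side, $T=1/2$, $\psi=0$ and $\phi=|x'|^2-nx_n^2-2(t-\frac14)$. The function $\phi$ is caloric, and $\partial_n\phi=0$ on $\Gamma$. For all uniformly close admissible data, the solution $U$ of the problem with zero Neumann condition on $\Gamma$ is uniformly close to $\phi$, and $u\ge U$. So there is no contact near $t=0$ or near $\partial\Gamma$. There is contact somewhere, since otherwise $u=U$ would lie below the obstacle at $(0,\frac38)$. Up to the first time of contact $v$ is smooth near $\Gamma$, and $v=|\nabla v|=0$ at a first contact point. By (\ref{submean}) that point has order at least $2$.
\end{remark}

\subsection{The free boundary for arbitrary data}\label{arbitrary}

We close with a consequence for every solution, obtained by comparing the solution with its own translates. For a point with $1<\kappa(X)<\infty$ let
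$$
V(X):=\{\xi=(\xi',\xi_t)\in\R^{n-1}\times\R:\ \partial_\xi p\equiv0\text{ for every blow up }p\text{ at }X\}.
$$
The functions $\xi'\cdot\nabla_{x'}p$ and $\xi_t\partial_tp$ have different homogeneities, so $V(X)$ has the form $V'\times\R$ or $V'\times\{0\}$. Also $\dim V(X)\le n-1$, since a caloric function of $x_n$ alone is affine. For points of even order a stratification of this kind is given in \cite{DGPT}, and for increasing solutions in \cite{CCT}. For the rectifiability of the free boundary in the elliptic problem see Focardi and Spadaro \cite{FS}.

\begin{thm}\label{strata}
Let $u$ solve (\ref{problem}), let $k\ge1$ and let $X\in S_k\setminus S_{k+1}$. Then, in a neighborhood of $X$, the set $S_k$ is contained in a graph over $V(X)$ that is Lipschitz for the Euclidean distance of space-time. Consequently, for $0\le m\le n-1$, the set $\{1<\kappa<\infty,\ \dim V\le m\}$ is covered by countably many Lipschitz graphs of dimension at most $m$. In particular, countably many Lipschitz hypersurfaces of $\R^{n-1}\times\R$ cover all free boundary points of finite order.
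\end{thm}

\begin{proof}
It suffices to show that, near $X$, the orthogonal projection of $S_k$ to $V(X)$ shrinks distances by at most a fixed factor; the other assertions then follow from Lindel\"of's theorem. If this fails, there are $X_j\ne\bar X_j$ in $S_k$, tending to $X$, such that $(X_j-\bar X_j)/|X_j-\bar X_j|$ converges to a unit vector $\xi\perp V(X)$.

Apply (\ref{negative}) to $v^{X_j}-v^{\bar X_j}$, with $\delta=C|X_j-\bar X_j|$. Divide by $|X_j-\bar X_j|^2$ and let $j\to\infty$. By dominated convergence,
\begin{equation}\label{tangent}
\Phi_k\big([\partial_\xi v^X]_r\big)\le Cr^{2k+4}\qquad\text{for }0<r\le\rho .
\end{equation}

If $\xi_t\ne0$, then $V(X)=V'\times\{0\}$, and so some blow up $p$ depends on $t$. In this case put $\zeta:=\xi_t\partial_tp$ and $l:=2$. If $\xi_t=0$, then some blow up $p$ has $\zeta:=\xi'\cdot\nabla_{x'}p\not\equiv0$, and we put $l:=1$. Multiply (\ref{tangent}) by $r^{2l}/M(r)^2$ and let $r\to0$ along a sequence that produces $p$. Since $M(r)=r^{\kappa+o(1)}$ and $\kappa\le k+1$, the right side tends to zero. By (\ref{strong}),
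\begin{equation}\label{contra}
\Phi_k(\hat\zeta)\le0 .
\end{equation}
Here $\hat\zeta\ne0$ and $-L\hat\zeta=\lambda\hat\zeta$, with $\lambda=\kappa-l\le k$.

If $\lambda=k$, then $\kappa=k+1$, and this number is odd because $X\notin S_{k+1}$. By Lemma \ref{class}(i), $\hat\zeta$ is a polynomial that is odd in $y_n$. Then Theorem \ref{mono}(a) contradicts (\ref{contra}).

If $\lambda<k$, observe that $\zeta$ is a limit of difference quotients of $p$. Each of them is a multiple of a difference of two solutions of polynomial growth, so it satisfies (\ref{monoineq}) with $g=0$ for $0\le\tau\le1$. The quotients converge in $L^2(\gamma)$ for each $\tau$, by (\ref{known}) and dominated convergence. Integrate (\ref{monoineq}) and pass to the limit, using Fatou's lemma and the lower semicontinuity of $\DD_k$:
$$
\big(e^{2(k-\lambda)}-1\big)\Phi_k(\hat\zeta)\ge2\DD_k(\hat\zeta)\int_0^1e^{2(k-\lambda)\tau}d\tau .
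$$
The right side is positive by Theorem \ref{mono}(c), which again contradicts (\ref{contra}).
\end{proof}

\end{document}
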